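\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Hd}{\dot H^1}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Scattering for the energy-critical ZK equation]{Large data scattering for the focusing energy-critical Zakharov--Kuznetsov equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing energy-critical Zakharov--Kuznetsov equation $\partial_tu+\partial_x\Delta u+\partial_x(u^5)=0$ in $\R^3$. We prove that a solution whose energy and gradient norm are smaller than those of the ground state is global and scatters in $\dot H^1$. The threshold is sharp, and the data need not have any symmetry or finite mass. The proof follows the compactness method of Kenig and Merle. Rigidity comes from a monotonicity formula for the energy, valid up to the threshold, and from a transverse Morawetz estimate whose weight solves a Monge--Amp\`ere equation adapted to the trajectory of the solution.
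\end{abstract}

\maketitle

\section{Introduction}

This paper deals with real solutions of the Initial Value Problem (IVP) for the focusing quintic Zakharov--Kuznetsov (ZK) equation,
\begin{equation}\label{zk}
\begin{cases}
\partial_tu+\partial_x\Delta u+\partial_x(u^5)=0,\quad z=(x,y)\in\R\times\R^2,\ t\in\R,\\
u(0,z)=u_0(z).
\end{cases}
\end{equation}
The equation with a quadratic nonlinearity was derived in \cite{ZK} for ion-acoustic waves in a magnetized plasma. With a general power, it is the higher-dimensional counterpart of the generalized Korteweg--de Vries (gKdV) equation.

The flow of \eqref{zk} preserves
\begin{equation*}
M[u]=\int u^2\,dz\qquad\text{and}\qquad E[u]=\frac12\int|\nabla u|^2dz-\frac16\int u^6dz .
\end{equation*}
The scaling $u\mapsto\lambda^{-1/2}u(t/\lambda^3,z/\lambda)$ leaves both the equation and $E$ unchanged, so the problem is critical in the energy space $\Hd(\R^3)$. Local well-posedness in this space, and global well-posedness for small data, are due to Gr\"unrock \cite{Gr}. The ground state
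$$W(z)=(1+|z|^2/3)^{-1/2},\qquad \Delta W+W^5=0,$$
is a stationary solution, and so it does not scatter. The question we address is whether everything below $W$ does.

We first recall what is known on scattering for equations of KdV type. For the defocusing gKdV equation, large data scattering was proved by Dodson \cite{Do} in the mass-critical case and by Farah, Linares, Pastor and Visciglia \cite{FLPV} in the supercritical case. Extensions to defocusing equations of Benjamin--Ono type are in \cite{KK} and \cite{CLS}. This one-dimensional theory originates in Tao's observation \cite{Tao} that, for the defocusing sign, energy travels to the left faster than mass. For the focusing sign, Farah, Linares and Pastor obtained global existence below the ground state for gKdV \cite{FLP1} and for the two-dimensional ZK equation \cite{FLP2}, but not scattering in that whole region. In higher dimensions, the scattering results we found in the literature concern small data (see \cite{HK}, \cite{CK} and the related critical theory in \cite{Ki}) or prescribed final states \cite{Se}.

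For the focusing energy-critical Schr\"odinger equation, the corresponding question was answered by Kenig and Merle \cite{KM} for radial data. The symmetry was removed by Killip and Visan \cite{KV} in dimensions five and higher, by Dodson \cite{Do4} in dimension four, and recently by Su and Zhao \cite{SZ} in dimension three. Our main result answers it for \eqref{zk}. We write $U(t)=e^{-t\partial_x\Delta}$ for the linear group.

\begin{theorem}\label{main}
Let $u_0\in\Hd(\R^3)$ satisfy $E[u_0]<E[W]$. If $\|\nabla u_0\|_{L^2}<\|\nabla W\|_{L^2}$, then the solution $u$ of \eqref{zk} is global,
$$\|u\|_{L^{16/3}_xL^{16}_{y,t}}\le C(E[u_0]),$$
and there are $\phi^\pm\in\Hd(\R^3)$ such that
$$\lim_{t\to\pm\infty}\|u(t)-U(t)\phi^\pm\|_{\Hd}=0.$$
If $\|\nabla u_0\|_{L^2}\ge\|\nabla W\|_{L^2}$, then $u$ scatters in neither time direction.
\end{theorem}

The last assertion is elementary, and we do not claim that those solutions blow up. The proof of the first assertion needs two transverse variables, so it does not settle the analogous problem for the focusing gKdV equation.

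As in \cite{KM} and \cite{FLPV}, a failure of the theorem produces a critical solution whose orbit is precompact up to symmetries. The usual ways of excluding it are not available. Tao's comparison fails already for the linear ZK flow, since the speed $3\xi^2+|\eta|^2$ in the $x$ direction is not a monotone function of the energy $\xi^2+|\eta|^2$. There is no Galilean invariance to control the position of the solution. Moreover, its mass may be infinite, as that of $W$ is. We proceed in three steps.

First, we show that at \emph{every} function $u$ below the ground state, the Hessian of $E$ is coercive on the $\Hd$-orthogonal complement of $u$. Applied to $\partial_xu$, this gives a sign to the energy flux in spite of the focusing nonlinearity. As a result, the critical solution drifts to the left with a speed bounded from below.

Second, this drift separates the solution from its own low frequency waves, and we deduce that it has finite mass and a fixed scale. Here we follow the scheme of \cite{KV}, which rests on the double Duhamel argument of \cite{CKSTT}. The drift replaces the fast dispersive decay that is available there.

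Third, we use a virial identity in the variable $y$, of the kind known for the Kadomtsev--Petviashvili equation \cite{Sa}. Nothing is known about the transverse position $y(t)$ except that it moves at bounded speed, so a weight with a fixed center is of little use. We take instead the convex potential that transports a neighborhood of the whole path $y([0,T])$ onto the unit disc. This use of optimal transport is borrowed from Serre's compensated integrability \cite{Ser}. The identity contains the singular operator $\partial_x^{-1}$, which we control by the fact that the critical solution emits no radiation.

The paper is arranged as follows. Section \ref{s2} contains the linear and variational estimates, and Section \ref{s3} the local and perturbation theory. The critical solution is constructed in Section \ref{s4}. Its drift and the finiteness of its mass are proved in Section \ref{s5}. In Section \ref{s6} we show that it cannot exist.

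\section{Notation and preliminaries}\label{s2}

We write $a\lesssim b$ if $a\le Cb$, and we set $\langle N\rangle=1+N$. The norm of $L^p(\R^3)$ is $\|\cdot\|_p$ and $(\cdot,\cdot)$ is the $L^2$ pairing. The frequency variable is $\zeta=(\xi,\eta)\in\R\times\R^2$. Thus $U(t)$ has symbol $e^{it\omega}$, where $\omega=\xi|\zeta|^2$. We denote by $\mathcal D$ the set of $\phi$ with $\widehat\phi\in C_0^\infty(\R^3\setminus\{0\})$.

Fix an even $\varphi\in C_0^\infty((-2,2))$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-1,1]$. For $N,\eps>0$ let $P_{\le N}$ and $Q_{\le\eps}$ have symbols $\varphi(|\zeta|/N)$ and $\varphi(\xi/\eps)$. Put $P_N=P_{\le N}-P_{\le N/2}$ and $P_{>N}=1-P_{\le N}$, and define $Q_\eps$, $Q_{>\eps}$ likewise. Sums over frequencies run over $2^{\mathbb Z}$. These operators are uniformly bounded in all the mixed Lebesgue norms below, and $P_N=P_N(P_{N/2}+P_N+P_{2N})$. If $\cM$ is the Hardy--Littlewood maximal operator, then
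\begin{equation}\label{max}
|P_N\phi|\lesssim N^{-1}\cM(|\nabla\phi|).
\end{equation}
We often bound $|\phi|\le\sum_N|P_N\phi|$ by optimizing pointwise between two estimates, as in \cite{He}.

\subsection{Linear estimates}
We start with some oscillatory integrals (compare \cite{LS}).

\begin{lemma}\label{osc}
Let $\psi\in C_0^\infty(\R^3\setminus\{0\})$ and $K_N(t,z)=\int e^{i(z\cdot\zeta+t\omega)}\psi(\zeta/N)\,d\zeta$. Then
\begin{align}
|K_N(t,z)|&\lesssim N^3(1+N^3|t|)^{-1},\label{k1}\\
|\partial_x^jK_N(t,z)|&\lesssim N^{3+j}(1+N^3|t|)^{-4/3},&&j=1,2,\label{k2}\\
|\partial_x^jK_N(t,z)|&\lesssim N^{3+j}(1+N|x|)^{-3}\quad\text{if }|x|\ge C_\psi N^2|t|,&&j=0,1,2.\label{k3}
\end{align}
Moreover,
\begin{equation}\label{k4}
\|\partial_xU(t)P_NQ_\eps\phi\|_\infty\lesssim(\eps/N)^{2/3}|t|^{-4/3}\|\phi\|_1.
\end{equation}
\end{lemma}

\begin{proof}
The Hessian of $\omega$ is $\left(\begin{smallmatrix}6\xi&2\eta^T\\2\eta&2\xi I\end{smallmatrix}\right)$, which has rank at least two for $\zeta\ne0$. So \eqref{k1} follows from stationary phase in two variables \cite{Li}. Integration by parts in $\xi$ gives \eqref{k3}.

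After integration in $\eta$, the kernel of $\partial_xU(t)$ is a constant multiple of
$$\frac1t\int e^{i\Phi(\xi)}d\xi,\qquad\Phi(\xi)=t\xi^3+x\xi-\frac{|y|^2}{4t\xi}.$$
Since $|\Phi'''|=6|t|+3|y|^2/(2|t|\xi^4)\ge6|t|$, van der Corput's lemma on each half-line bounds this kernel by $C|t|^{-4/3}$. Together with the trivial bound, this proves \eqref{k2}. It also proves \eqref{k4} when $\sigma=\eps/N\gtrsim1$.

For small $\sigma$, rescale $\xi$ by $\eps$ and $\eta$ by $N$. The kernel in \eqref{k4} becomes $\eps^2N^2$ times an oscillatory integral over $|\xi|\sim|\eta|\sim1$, whose phase has nonlinear part $t\eps N^2\,\xi(\sigma^2\xi^2+|\eta|^2)$. The Hessian determinant $8\xi(3\sigma^2\xi^2-|\eta|^2)$ stays away from zero. Hence the kernel is $O(\eps^2N^2(1+\eps N^2|t|)^{-3/2})$, which implies \eqref{k4}.
\end{proof}

By \eqref{k1} and density, $\|U(t)\phi\|_6\to0$ as $|t|\to\infty$ for every $\phi\in\Hd$.

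For a time interval $I$ and $0\le\theta\le7/16$ we introduce the following spaces on $I\times\R^3$:
$$Z_\theta=L^{1/\theta}_xL^{2/(1-2\theta)}_{y,t},\qquad Y=L^{8/7}_xL^{8/5}_{y,t}=(Z_{1/8})',\qquad S=L^{16/3}_xL^{16}_{y,t}.$$
We write $S(I)$, and so on, when the interval matters. In $Y$ and $S$ the inner exponent is the larger one. By the reverse Minkowski inequality, $\|F\|_{Y(I)}^{8/5}$ and $\|u\|_{S(I)}^{16}$ are therefore superadditive in $I$. They are also continuous in the endpoints. In particular, if $\|u\|_{S(I)}\le L$, then $I$ splits into at most $1+(L/\delta)^{16}$ intervals on which $\|u\|_S\le\delta$. We set
\begin{gather*}
\|v\|_{X_N}=\|v\|_{L^\infty_tL^2_z}+\sup_{0\le\theta\le7/16}N^{1-4\theta}\|v\|_{Z_\theta},\\
\|u\|_{X^s}^2=\sum_NN^{2s}\|P_Nu\|_{X_N}^2,\qquad\|F\|_{\cN^s}^2=\sum_NN^{2s+1}\|P_NF\|_Y^2 .
\end{gather*}
These spaces are modeled on those of Kenig, Ponce and Vega \cite{KPV}.

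\begin{lemma}\label{str}
If $s\ge0$ and $t_0\in[-\infty,\infty]$ lies in the closure of $I$, then
$$\Big\|U(t)\phi-\int_{t_0}^tU(t-t')\partial_xF(t')\,dt'\Big\|_{X^s(I)}\lesssim\|\phi\|_{\dot H^s}+\|F\|_{\cN^s(I)}.$$
\end{lemma}

\begin{proof}
By scaling it suffices to treat frequency one. Let $T\phi=U(t)\psi(D)\phi$. Then $TT^*F(x)=\int B(x-x')F(x')\,dx'$, where $B(x)$ is the convolution in $(t,y)$ with a kernel of the form $K_1(t,x,y)$. Since $\partial_\xi\omega=3\xi^2+|\eta|^2\sim1$, the change of variable $\xi\mapsto\omega$ shows that $B(x)$ is a bounded multiplier on $L^2_{y,t}$, uniformly in $x$. By \eqref{k1} and \eqref{k3} it maps $L^1_{y,t}$ to $L^\infty_{y,t}$ with norm $O(|x|^{-1})$. Interpolation and the Hardy--Littlewood--Sobolev inequality give $T:L^2\to Z_\theta$. By duality, the operator $F\mapsto\int_JU(t-t')\psi(D)F\,dt'$ maps $Y$ to $L^\infty_tL^2_z\cap Z_\theta$, uniformly in the interval $J$.

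For the retarded integral in $Z_\theta$ we use the argument of Christ and Kiselev \cite{ChK} in mixed norms, as in \cite{MR}. Let $\|F\|_Y=1$ and $\mu(t)=\|F\|_{Y((-\infty,t])}^{8/5}$. The preimages under $\mu$ of the dyadic intervals of length $2^{-j}$ are intervals $J_{j,l}$, and $\|F\|_{Y(J_{j,l})}\le2^{-5j/8}$ by superadditivity. Up to a set which does not contribute, $\{t'<t\}$ is the disjoint union of the sets $J_{j,l}\times J_{j,l+1}$ with $j\ge1$ and $l$ even. Both exponents of $Z_\theta$ are at least two, so functions with disjoint time supports can be summed in $\ell^2$. Level $j$ thus contributes $O(2^{j/2}2^{-5j/8})$, which is summable.
\end{proof}

\begin{lemma}\label{prod}
For functions with values in $\Hd$ and for $s\ge0$,
\begin{gather}
\|u\|_S^2\lesssim\|u\|_{X^1}\sup_NN^{-1/2}\|P_Nu\|_{L^\infty_{t,z}},\qquad\|u\|_S+\|u\|_{L^{12}_{t,z}}\lesssim\|u\|_{X^1},\label{emb}\\
\|u_1\cdots u_5\|_{\cN^s}\lesssim\sum_i\|u_i\|_{X^s}\prod_{j\ne i}\|u_j\|_S.\label{mult}
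\end{gather}
\end{lemma}

\begin{proof}
Let $G_\alpha=\sup_NN^\alpha|P_Nu|$. Then $|u|\lesssim G_{1/2}^{1/2}G_{-1/2}^{1/2}$ and $|u|\lesssim G_1^{1/3}G_{-1/2}^{2/3}$. The norms of $G_{1/2}$ in $Z_{3/8}$, of $G_1$ in $Z_{1/4}=L^4_{t,z}$, and of $G_{-1/2}$ in $L^\infty_{t,z}$ are all $O(\|u\|_{X^1})$. This proves \eqref{emb}.

Next write $u_1\cdots u_5=\sum_N\Pi_N$, where
\begin{equation}\label{tele}
\Pi_N=\sum_iP_Nu_i\prod_{j<i}P_{\le N}u_j\prod_{j>i}P_{\le N/2}u_j .
\end{equation}
The spectrum of $\Pi_N$ lies in $|\zeta|\le10N$, so Schur's test gives
\begin{equation}\label{schur}
\|u_1\cdots u_5\|_{\cN^s}^2\lesssim\sum_NN^{2s+1}\|\Pi_N\|_Y^2 .
\end{equation}
Placing $P_Nu_i$ in $Z_{1/8}$ and the other four factors in $S$, we obtain \eqref{mult}.
\end{proof}

\subsection{Variational estimates}
Put $E_W=E[W]$, so that $\|\nabla W\|_2^2=\|W\|_6^6=3E_W$. The sharp Sobolev inequality \cite{Au}, \cite{Ta} is
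\begin{equation}\label{sob}
\|\phi\|_6^6\le(3E_W)^{-2}\|\nabla\phi\|_2^6 .
\end{equation}
Let $\partial_1,\partial_2,\partial_3$ be the derivatives along any orthonormal basis. Dilating each of the three variables separately in \eqref{sob}, we get
\begin{equation}\label{asob}
\tfrac13\|\phi\|_6^6\le E_W^{-2}\|\partial_1\phi\|_2^2\|\partial_2\phi\|_2^2\|\partial_3\phi\|_2^2 .
\end{equation}
Define
$$\cW=\{u\in\Hd:\ E[u]<E_W,\ \|\nabla u\|_2^2\le3E_W\}.$$
By \eqref{sob},
\begin{equation}\label{trap}
\|\nabla u\|_2^2\le3E_W\quad\Longrightarrow\quad\|\nabla u\|_2^2\le3E[u].
\end{equation}
Thus the gradient inequality is strict in $\cW$, and a continuous curve in $\Hd$ of constant energy can neither enter nor leave $\cW$.

The next two lemmas give the signs in our two monotonicity formulas. The first extends to all of $\cW$ the classical second variation inequality at $W$.

\begin{lemma}[Coercivity of the Hessian]\label{hess}
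Let $u\in\cW$ and $\delta=\frac23(1-E[u]/E_W)$. For every real $\phi\in\Hd$,
$$\|\nabla\phi\|_2^2-5\int u^4\phi^2\ge\delta\|\nabla\phi\|_2^2-\frac4{3E_W}(\nabla u,\nabla\phi)^2 .$$
\end{lemma}

\begin{proof}
By homogeneity we may assume $\|\nabla\phi\|_2^2=3E_W-\|\nabla u\|_2^2$. With $p=(\nabla u,\nabla\phi)$ we then have $\|\nabla(u\pm\phi)\|_2^2=3E_W\pm2p$. Apply \eqref{sob} to $u+\phi$ and to $u-\phi$, and take the average. The odd terms cancel, so
$$\int u^6+15\int u^4\phi^2\le3E_W+\frac{4p^2}{E_W}.$$
Substituting $\int u^6=3\|\nabla u\|_2^2-6E[u]$, we find
$$5\int u^4\phi^2\le\|\nabla\phi\|_2^2-2(E_W-E[u])+\frac{4p^2}{3E_W}.$$
Finally, $2(E_W-E[u])=3\delta E_W\ge\delta\|\nabla\phi\|_2^2$.
\end{proof}

\begin{lemma}\label{two}
If $u\in\cW$, then $\|\partial_1u\|_2\|\partial_2u\|_2\le E[u]$ for any two orthonormal directions.
\end{lemma}

\begin{proof}
Let $\alpha_i=\|\partial_iu\|_2^2/E_W$ and $\sigma=\alpha_1+\alpha_2$. Then $\alpha_3\le3-\sigma$, and by \eqref{asob},
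$$2>2E[u]/E_W\ge\sigma+\alpha_3(1-\alpha_1\alpha_2).$$
If $\alpha_1\alpha_2>1$, then $\sigma>2$ and the right side is at least
$$\sigma-(3-\sigma)\Big(\frac{\sigma^2}4-1\Big)=2+\frac{(\sigma-2)^2(\sigma+1)}4>2,$$
which is impossible. Hence $\alpha_1\alpha_2\le1$, and so $2\sqrt{\alpha_1\alpha_2}\le\sigma\le2E[u]/E_W$.
\end{proof}

\section{Scattering criterion and perturbation theory}\label{s3}

A solution on $I$ is a function $u\in C(I;\Hd)$, belonging to $X^1(J)$ for each compact $J\subset I$, such that
\begin{equation}\label{duh}
u(t)=U(t)\phi-\int_{t_0}^tU(t-s)\partial_x(u^5)(s)\,ds,
\end{equation}
where $\phi=U(-t_0)u(t_0)$. We also consider \eqref{duh} with $t_0=\pm\infty$, in which case $\phi$ is the scattering state. The first three results are standard consequences of Lemmas \ref{str} and \ref{prod}.

\begin{proposition}[Small data theory]\label{small}
Given $K$, there is $\delta_0>0$ with the following property. If $\|\phi\|_{\Hd}\le K$, $\|U(t)\phi\|_{S(I)}\le\delta\le\delta_0$, and $t_0\in[-\infty,\infty]$ is in the closure of $I$, then \eqref{duh} has a unique solution on $I$. It satisfies $\|u\|_{S(I)}\le2\delta$ and $\|u\|_{X^1(I)}\lesssim K$. If $\phi\in H^4$, then $u\in C(I;H^4)$.
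\end{proposition}

\begin{proof}
On the set $\{\|u\|_{X^1}\le CK,\ \|u\|_S\le2\delta\}$, Lemma \ref{prod} gives
$$\|u^5\|_{\cN^1}\lesssim\delta^4K,\qquad\|u^5-v^5\|_{\cN^1}\lesssim(\delta^4+\delta^3K)\|u-v\|_{X^1}.$$
Hence the right side of \eqref{duh} is a contraction on this set. The difference estimate on short intervals gives uniqueness. Since $\|u^5\|_{\cN^s}\lesssim\delta^4\|u\|_{X^s}$, the iterates are bounded in $X^0\cap X^4$ when $\phi\in H^4$.
\end{proof}

Thus every $u_0\in\Hd$ has a maximal solution, defined on an interval $(T_-,T_+)$.

\begin{proposition}[Scattering criterion]\label{crit}
If $\|u\|_{S(I)}\le L$ and $t_0\in I$, then $\|u\|_{X^1(I)}\le C(L)\|u(t_0)\|_{\Hd}$. If $\|u\|_{S([t_0,T_+))}<\infty$, then $T_+=\infty$ and $U(-t)u(t)$ converges in $\Hd$ as $t\to\infty$. The same holds backward in time.
\end{proposition}

\begin{proof}
Split $I$ into boundedly many intervals on which $\|u\|_S$ is small, and absorb the nonlinear term on each one by \eqref{mult}. This gives the first bound. Next,
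$$\|U(-t_2)u(t_2)-U(-t_1)u(t_1)\|_{\Hd}\lesssim\|u\|_{S([t_1,t_2])}^4\|u\|_{X^1}\to0\qquad\text{as }t_1,t_2\to T_+.$$
If $T_+$ were finite, Proposition \ref{small} would extend $u$.
\end{proof}

\begin{proposition}[Perturbation theory]\label{pert}
Let $\tilde u\in C(I;\Hd)$ solve $\partial_t\tilde u+\partial_x(\Delta\tilde u+\tilde u^5)=\partial_xF$ in the integral sense, with $\|\tilde u\|_{X^1(I)}\le L$. Suppose that $t_0\in I$ and
$$\|u_0-\tilde u(t_0)\|_{\Hd}+\|F\|_{\cN^1(I)}\le\eps\le\eps_0(L).$$
Then the solution with $u(t_0)=u_0$ exists on $I$, and $\|u-\tilde u\|_{X^1(I)}\le C(L)\eps$.
\end{proposition}

\begin{proof}
Split $I$ into $O_L(1)$ intervals on which $\|\tilde u\|_S\le\delta$. On each of them, for $\|w_1\|_{X^1},\|w_2\|_{X^1}\le\delta$,
$$\|(\tilde u+w_1)^5-(\tilde u+w_2)^5\|_{\cN^1}\lesssim\delta^3(L+\delta)\|w_1-w_2\|_{X^1}.$$
For $\delta=\delta(L)$ small, the equation for $w=u-\tilde u$ is solved by contraction on the successive intervals. The bound on $w$ grows by a fixed factor at each step.
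\end{proof}

\begin{remark}\label{approx}
On compact intervals, every solution is therefore a limit in $C_t\Hd$ of $H^4$ solutions. It follows that $E$ is conserved and that $\cW$ is invariant. If $u(t_0)\in L^2$, we approximate the data in $H^1$ and obtain $M[u(t)]\le M[u(t_0)]$ from Fatou's lemma. Exchanging $t$ and $t_0$ shows that $M$ is conserved.
\end{remark}

The next lemma allows us to extract a single profile rather than a full profile decomposition.

\begin{lemma}[Decoupling]\label{dec}
Let $v\in X^1(\R)$, and let $w_n$ be global solutions, bounded in $X^1(\R)$. Suppose that $U(-t_n)w_n(t_n)\rightharpoonup0$ in $\Hd$, where $t_n\to\bar t\in[-\infty,\infty]$. Then
$$\|(v+w_n)^5-v^5-w_n^5\|_{\cN^1(\R)}\to0.$$
\end{lemma}

\begin{proof}
We first show that $w_n(t)\rightharpoonup0$ for every $t$. For $\phi\in\mathcal D$,
$$(U(-t)w_n(t),\phi)=(U(-t_n)w_n(t_n),\phi)+\int_{t_n}^t(w_n^5(s),\partial_xU(s)\phi)\,ds.$$
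By the Arzel\`a--Ascoli theorem, every subsequence has a further subsequence along which $w_n(t)\rightharpoonup w(t)$ for all $t$. Fatou's lemma gives $w\in X^1(\R)$, and Rellich's theorem gives $w_n^5(s)\rightharpoonup w^5(s)$ in $L^{6/5}$. The part of the integral with $|s|>T$ is $O(\|U(s)\phi\|_{Z_{1/8}(|s|>T)})$ uniformly in $n$, and this tends to zero as $T\to\infty$. So $w$ satisfies \eqref{duh} with $t_0=\bar t$ and zero free term. On an interval $J$ adjacent to $\bar t$ we get $\|w\|_{X^1(J)}\lesssim\|w\|_{S(J)}^4\|w\|_{X^1(J)}$. Hence $w=0$ on $J$ if $\|w\|_{S(J)}$ is small, and finitely many such steps give $w\equiv0$.

It remains to treat products $u_1\cdots u_5$ in which $u_1=v$, $u_2=w_n$, and the other factors are bounded in $X^1$. By \eqref{mult} we may assume that the spectrum of $v$ is a compact subset of $\R^3\setminus\{0\}$. We use \eqref{tele} and \eqref{schur}.

For small $N$ we have $\Pi_N=0$. For large $N$ the term $i=1$ vanishes. In the other terms we place $P_Nu_i$ in $Z_{3/32}$, the factor $v\in Z_{7/16}\cap L^\infty_{t,z}$ in $L^{32/7}_xL^{32}_{y,t}$, and the remaining three factors in $S$. This gives $N^{3/2}\|\Pi_N\|_Y\lesssim_vN^{-1/8}$, uniformly in $n$.

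So it suffices to show that $\|\Pi_N\|_Y\to0$ for fixed $N$. In each term of \eqref{tele}, approximate the factor containing $v$, in $Z_{1/8}$ or in $S$, by a bounded function with compact support. The other factors are uniformly bounded, and the one containing $w_n$ tends to zero pointwise. Dominated convergence ends the proof.
\end{proof}

\section{Existence and precompactness of a critical solution}\label{s4}

For $0\le E<E_W$, let $\mathcal L(E)$ be the supremum of $\|u\|_{S(I)}$ over all compact intervals $I$ and all solutions on $I$ with values in $\cW$ and energy at most $E$. Set
$$E_C=\sup\{E<E_W:\ \mathcal L(E)<\infty\}.$$
By \eqref{trap} and Proposition \ref{small}, $E_C>0$. Our goal is to prove that $E_C=E_W$. \emph{From now on we assume that $E_C<E_W$.}

Let $G$ be the group of isometries $g_{\lambda,z_0}\phi=\lambda^{-1/2}\phi((\cdot-z_0)/\lambda)$ of $\Hd$. If $g_n$ leaves every compact subset of $G$, then $g_n\phi\rightharpoonup0$ for each $\phi$.

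\begin{lemma}\label{ps}
Let $u_n$ be solutions on $[a_n,b_n]\ni0$ with values in $\cW$. Suppose that $\limsup E[u_n]\le E_C$ and that $\|u_n\|_{S([a_n,0])}$ and $\|u_n\|_{S([0,b_n])}$ both tend to infinity. Then there are $g_n\in G$ such that a subsequence of $g_nu_n(0)$ converges in $\Hd$.
\end{lemma}

\begin{proof}
We pass to subsequences freely. By Proposition \ref{small}, $\|U(t)u_n(0)\|_{S(\R)}\gtrsim1$. By \eqref{emb}, after a scaling and a translation there are $t_n$ with $|P_1U(-t_n)u_n(0)|\gtrsim1$ at $z=0$. Shift time so that the initial time becomes $t_n$. Then
$$u_n(t_n)=U(t_n)\phi+r_n,\qquad\phi\ne0,\qquad U(-t_n)r_n\rightharpoonup0.$$
We may assume that $t_n\to\pm\infty$ or, after modifying $\phi$, that $t_n=0$. Then
\begin{align*}
\|\nabla u_n(t_n)\|_2^2&=\|\nabla\phi\|_2^2+\|\nabla r_n\|_2^2+o(1),\\
E[u_n]&=E[U(t_n)\phi]+E[r_n]+o(1).
\end{align*}
The second line follows from the Brezis--Lieb lemma \cite{BL} if $t_n=0$, and from $\|U(t_n)\phi\|_6\to0$ otherwise. By the first line, \eqref{trap} applies to both pieces for large $n$. In particular $\limsup E[r_n]<E_C$. So the solutions with $w_n(t_n)=r_n$ are global and bounded in $X^1(\R)$.

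Let $v$ be the solution of \eqref{duh} with $t_0=\lim t_n$, so that $v(t_n)-U(t_n)\phi\to0$ in $\Hd$. Suppose that $\|\nabla r_n\|_2$ stays away from zero. Then $E[v]<E_C$, and hence $v\in X^1(\R)$. By Lemma \ref{dec}, Proposition \ref{pert} applies with $\tilde u=v+w_n$. It bounds $\|u_n\|_S$ uniformly, which is a contradiction. Therefore $r_n\to0$.

If $t_n\to+\infty$, then $\|U(t-t_n)u_n(t_n)\|_{S([t_n,\infty))}\to0$, and Proposition \ref{small} contradicts the hypothesis. The case $t_n\to-\infty$ is symmetric. So $t_n=0$ and $u_n(0)\to\phi$.
\end{proof}

\begin{theorem}[Existence of a critical solution]\label{crs}
There exist a compact set $\cK\subset\Hd\setminus\{0\}$, a global solution $u$ with values in $\cW$ and energy $E_C$, and parameters $0<\lambda(t)\le1$, $z(t)=(x(t),y(t))$, such that
\begin{equation}\label{ap}
u(t)\in g_{\lambda(t),z(t)}\cK\qquad\text{for all }t.
\end{equation}
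Moreover, for each $L$ there is $C_L$ such that
\begin{equation}\label{loc}
|s-t|\le L\lambda(t)^3\ \Longrightarrow\ C_L^{-1}\le\frac{\lambda(s)}{\lambda(t)}\le C_L,\quad|z(s)-z(t)|\le C_L\lambda(t).
\end{equation}
\end{theorem}

\begin{proof}
Let $\cC$ be the set of data in $\cW$, of energy $E_C$, whose solutions have infinite $S$ norm on both $(T_-,0]$ and $[0,T_+)$. It is invariant under $G$ and under the flow. By Proposition \ref{pert} it is closed, and by Lemma \ref{ps} it is sequentially compact modulo $G$.

It is also nonempty. Indeed, there are solutions with energy at most $E_C+1/n$ whose $S$ norms tend to infinity. Choose the origin of time so that the norms on its two sides are equal. The limit given by Lemma \ref{ps} lies in $\cC$, by Proposition \ref{pert} and the definition of $E_C$.

The function $\phi\mapsto\sup_{N>0}N^{-1/2}\|P_N\phi\|_\infty$ is continuous, $G$-invariant, and positive on $\cC$. So it is at least $2c>0$ there. Put $\cK=\{\phi\in\cC:|P_1\phi(0)|\ge c\}$; then $G\cK=\cC$. If $\phi_n\in\cK$ and $g_n\phi_n$ converges, then $g_n$ stays in a compact set, since otherwise a subsequence of $\phi_n$ would tend weakly to zero. Hence $\cK$ is compact. Every solution $u$ with data in $\cC$ thus satisfies \eqref{ap} on its lifespan, for some $\lambda(t)>0$ and $z(t)$.

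\emph{These solutions are global.} Data in $\cK$ have a uniform existence time, so $T_+-t\gtrsim\lambda(t)^3$. If $T_+<\infty$, then $\lambda(t)\to0$ and $\|P_Nu(t)\|_2\to0$ as $t\to T_+$, for each $N$. Since $\|\partial_xP_N(u^5)\|_2\lesssim N^2\|u\|_6^5$, Duhamel's formula gives $\|P_Nu(t)\|_2\lesssim N^2(T_+-t)$. Therefore
$$\|u(t)\|_2\lesssim N^2(T_+-t)+N^{-1}\qquad\text{for every }N.$$
Conservation of mass forces $u=0$, which is absurd. The same applies to $T_-$.

By Proposition \ref{pert}, the set $\{u(s):u(0)\in\cK,\ |s|\le L\}$ is compact, and it does not contain $0$. So the elements $g$ for which $g\cK$ meets it lie in a compact subset of $G$. After scaling, this is \eqref{loc}.

\emph{One of them has bounded scale.} Fix such a solution. We claim that for each $n$ there is $t_n$ such that $\lambda(s)\le2\lambda(t_n)$ whenever $|s-t_n|\le n\lambda(t_n)^3$. Otherwise there is a sequence $s_j$ with $|s_{j+1}-s_j|\le n\lambda(s_j)^3$ and $\lambda(s_{j+1})>2\lambda(s_j)$. Then $|s_j-s_0|\le n\lambda(s_j)^3$, and \eqref{loc} gives $\lambda(s_j)\le C_n\lambda(s_0)$ for all $j$, which is impossible.

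A subsequence of $g_{\lambda(t_n),z(t_n)}^{-1}u(t_n)$ converges in $\cK$. By Proposition \ref{pert}, the rescaled solutions converge at each time. By \eqref{loc}, their parameters at that time stay in a compact subset of $G$. The limit solution therefore satisfies \eqref{ap} with $\lambda\le2$. One more rescaling ends the proof.
\end{proof}

\section{Drift and finite mass of the critical solution}\label{s5}

In this section and the next, $u$ is the solution of Theorem \ref{crs} and $f=u^5$. Constants may depend on $u$. By \eqref{ap} and $\lambda\le1$,
\begin{equation}\label{tight}
\lim_{R\to\infty}\sup_t\int_{|z-z(t)|>R}(|\nabla u|^2+u^6)\,dz=0,\qquad\lim_{N\to0}\sup_t\|\nabla P_{\le N}u(t)\|_2=0.
\end{equation}

\subsection{Monotonicity of the energy}
Let $e=\frac12|\nabla u|^2-\frac16u^6$.

\begin{lemma}\label{mono}
Let $\chi\in C_0^\infty(\R)$ be real and let $\Psi'=\chi^2$. For $t_1<t_2$,
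$$\Big[\int\Psi(x)e\,dz\Big]_{t_1}^{t_2}\le-c\int_{t_1}^{t_2}\|\chi\,\partial_xu\|_6^2\,dt+C\|\chi'\|_\infty^2(t_2-t_1).$$
\end{lemma}

\begin{proof}
By Remark \ref{approx} and Fatou's lemma, it suffices to consider $H^4$ solutions in $\cW$ with energy close to $E_C$. Let $w=\Delta u+u^5$. Then $\partial_te=-\operatorname{div}(w_x\nabla u)+\frac12\partial_x(w^2)$. With $\phi=\chi u_x$, integration by parts gives
\begin{align*}
\frac d{dt}\int\Psi e&=\int\chi^2u_x(\Delta u_x+5u^4u_x)-\frac12\int\chi^2w^2\\
&\le-\|\nabla\phi\|_2^2+5\int u^4\phi^2+\int(\chi')^2u_x^2 .
\end{align*}
Moreover,
$$(\nabla u,\nabla\phi)=\int\chi'\Big(u_x^2-\frac12|\nabla u|^2\Big)=O(\|\chi'\|_\infty).$$
Lemma \ref{hess} and Sobolev's inequality conclude the proof.
\end{proof}

\begin{proposition}[Drift]\label{drift}
There are $c_0,C_0>0$ such that
\begin{equation}\label{dr}
x(s)-x(t)\le C_0-c_0(s-t)\qquad\text{for all }s\ge t.
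\end{equation}
\end{proposition}

\begin{proof}
Put $t_0=t$, $t_{j+1}=t_j+\lambda(t_j)^3$ and $D_n=\sum_{j<n}\lambda(t_j)$. By \eqref{loc} we have $t_n\to\infty$, $\lambda\sim\lambda(t_j)$ on $[t_j,t_{j+1}]$, and $|x(s)-x(t)|\le C_1D_n$ on $[t,t_n]$. Also $t_n-t\le D_n$, because $\lambda\le1$.

By compactness there is $\rho$ such that $\|\partial_x\phi\|_{L^2(|z|<\rho)}\gtrsim1$ on $\cK$. Let $R=C_1D_n+\rho$. Choose $0\le\chi\le1$, equal to one for $|x-x(t)|\le R$ and to zero for $|x-x(t)|\ge2R$, with $|\chi'|\lesssim1/R$. Normalize $\Psi(x(t))=0$.

For $s\in[t,t_n]$, H\"older's inequality on the ball $|z-z(s)|<\rho\lambda(s)$ gives $\|\chi u_x(s)\|_6^2\gtrsim\lambda(s)^{-2}$. Since $|\Psi(x)-\Psi(x(s))|\le\min(|x-x(s)|,4R)$, \eqref{tight} gives
$$\int\Psi e(s)\,dz=E_C\,(x(s)-x(t))+o(R)\qquad\text{as }R\to\infty,$$
uniformly in $s$ and $t$. Lemma \ref{mono} now yields
$$E_C\,(x(t_n)-x(t))\le-cD_n+o(D_n).$$
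Thus $x(t_n)-x(t)\le C-c'D_n\le C-c'(t_n-t)$ for all $n$. Intermediate times are covered by \eqref{loc}.
\end{proof}

\subsection{Absence of radiation and spatial decay}
For $\phi\in\Hd$, interpolation between $L^2$ and $L^6$ gives $\|\phi(\cdot+h)-\phi\|_3\lesssim|h|^{1/2}\|\nabla\phi\|_2$. The kernel of $P_N$ has mean zero, so H\"older's inequality implies
\begin{equation}\label{bes}
\|P_N(\phi^5)\|_1\lesssim N^{-1/2}\|\nabla\phi\|_2\|\phi\|_6^4 .
\end{equation}

\begin{lemma}[Reduced Duhamel formula]\label{now}
For all $t,t'\in\R$ and $N>0$,
\begin{equation}\label{nw}
\begin{split}
U(t'-t)P_Nu(t)&=-\int_{-\infty}^tU(t'-s)\partial_xP_Nf(s)\,ds\\
&=\int_t^\infty U(t'-s)\partial_xP_Nf(s)\,ds .
\end{split}
\end{equation}
The integrals converge weakly in $L^2$ and absolutely in $L^\infty$. In particular,
\begin{equation}\label{linf}
\sup_t\|P_Nu(t)\|_\infty\lesssim N\sup_t\sup_{N/2\le N'\le2N}\|P_{N'}f(t)\|_1 .
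\end{equation}
\end{lemma}

\begin{proof}
Cover $\cK$ by finitely many small balls centered at functions in $C_0^\infty$. As $\lambda\le1$, this writes $u(s)$ as a small function in $\Hd$ plus a function bounded in $L^1$, uniformly in $s$. By \eqref{k1}, $(u(s),U(s)\phi)\to0$ as $|s|\to\infty$ for $\phi\in\mathcal D$. So $U(-s)u(s)\rightharpoonup0$, and \eqref{nw} follows from \eqref{duh}. The remaining statements follow from \eqref{k2} and \eqref{bes}.
\end{proof}

\begin{lemma}\label{l5}
Uniformly in $t$,
\begin{equation}\label{f1}
\|f(t)\|_1\lesssim1\qquad\text{and}\qquad\|P_Nf(t)\|_1\lesssim\langle N\rangle^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\beta(K)=\sup_t\sup_{0<N\le K}N^{-1/2}\|P_Nu(t)\|_\infty$. This function is nondecreasing, and $\beta(K)\to0$ as $K\to0$ by \eqref{tight}. From \eqref{max} we get $|P_{\le K}u|\lesssim\beta(K)^{2/3}\cM(|\nabla u|)^{1/3}$, so $\|P_{\le K}u\|_6\lesssim\beta(K)^{2/3}$. Also,
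$$\|u^5-(P_{\le K}u)^5\|_1\lesssim\|P_{>K}u\|_3\lesssim K^{-1/2}.$$
Apply \eqref{bes} to $P_{\le K}u$ and use \eqref{linf} for $N\le K^2$. We obtain
\begin{equation}\label{rec}
\beta(K^2)\lesssim\beta(K)^{8/3}+K^{1/2}.
\end{equation}
Hence $\tilde\beta(K)=\beta(K)+2K^{1/5}$ satisfies $\tilde\beta(K^2)\le\tilde\beta(K)^2$ for small $K$. It follows that $\beta(K)\lesssim K^\sigma$ on $(0,1]$ for some $\sigma>0$. Each use of \eqref{rec} improves $\sigma$ to $\min(4\sigma/3,1/4)$, so $\beta(K)\lesssim K^{1/4}$. Therefore
$$\|P_Nu\|_5^5\le\|P_Nu\|_\infty^3\|P_Nu\|_2^2\lesssim\min(N^{1/4},N^{-1/2}),$$
and $u$ is bounded in $L^5$. The second bound in \eqref{f1} follows from the first and \eqref{bes}.
\end{proof}

\begin{lemma}\label{decay}
The function $m(R)=\sup_t\int_{|x-x(t)|>R}|u(t,z)|^5dz$ satisfies $m(R)\lesssim R^{-1}$.
\end{lemma}

\begin{proof}
Let $R\ge4C_0$ and $x>x(t)+R$. We evaluate $P_Nu(t,z)$ by the integral over $s\ge t$ in \eqref{nw}. By \eqref{k2}, the part of $f(s,z')$ with $|x'-x(s)|>R/4$ contributes $O(Nm(R/4))$.

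On the remaining part, \eqref{dr} gives $x-x'\ge R/2$. We use \eqref{k3} for $s-t\le cR/N^2$ and \eqref{k2} for later times. By \eqref{f1}, the contribution is at most a constant times
$$N^2R(1+NR)^{-3}+(R/N^2)^{-1/3}\lesssim N^{2/3}R^{-1/3}.$$
For $x<x(t)-R$ we argue in the same way with the integral over $s\le t$.

Write $\cM=\cM(|\nabla u(t)|)$. Summing over $N\le H$ and using \eqref{max} for $N>H$, we get, for $|x-x(t)|>R$ and every $H>0$,
$$|u|\lesssim Hm(R/4)+H^{2/3}R^{-1/3}+H^{-1}\cM .$$
Optimizing in $H$ gives $|u|\lesssim(m(R/4)\cM)^{1/2}+R^{-1/5}\cM^{2/5}$, and so
$$|u|^5\lesssim m(R/4)\,\cM\,|u|^3+R^{-1}\cM^2 .$$
We integrate over $|x-x(t)|>R$. Since $\|\cM\|_2\lesssim1$, the Cauchy--Schwarz inequality and \eqref{tight} give $m(R)\le\frac18m(R/4)+CR^{-1}$ for large $R$. As $m$ is bounded, iteration proves the lemma.
\end{proof}

\subsection{Precompactness in $H^1$}

\begin{proposition}\label{h1}
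The set $\{u(t,\cdot+z(t)):t\in\R\}$ is precompact in $H^1$, and
\begin{equation}\label{lip}
|y(s)-y(t)|\lesssim1+|s-t|.
\end{equation}
\end{proposition}

\begin{proof}
Pairing the two formulas in \eqref{nw}, we find
$$\|P_Nu(t)\|_2^2\le\int_t^\infty\!\!\int_{-\infty}^t\big|\big(\partial_x^2U(s'-s)P_N^2f(s),f(s')\big)\big|\,ds\,ds' .$$
Put $\tau=s'-s$. For $\tau\le4C_0/c_0$ the integrand is $O(N^5)$. For larger $\tau$, split $f(s)$ according to whether $|x-x(s)|\le c_0\tau/8$ or not, and do the same with $f(s')$.

By \eqref{dr}, the supports of the two inner parts are at distance at least $c_0\tau/2$ in $x$. For $N$ below a fixed constant, \eqref{k3} applies and bounds their contribution by $CN^5(1+N\tau)^{-3}$. By \eqref{k2} and Lemma \ref{decay}, the terms containing an outer part are $O(N\tau^{-4/3}\tau^{-1})$. Hence, for small $N$,
\begin{equation}\label{low}
\|P_Nu(t)\|_2^2\lesssim\int_0^\infty\frac{N^5\tau\,d\tau}{(1+N\tau)^3}+N\int_1^\infty\tau^{-4/3}d\tau\lesssim N .
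\end{equation}

So $u$ has finite mass, which is conserved and positive. If $\lambda(t_n)\to0$, then \eqref{ap} gives $\|P_{>N}u(t_n)\|_2\to0$ for each $N$, and \eqref{low} forces $M[u]=0$. Therefore $\lambda(t)\sim1$. Precompactness in $H^1$ now follows from \eqref{ap} and \eqref{low}, and \eqref{lip} follows from \eqref{loc}.
\end{proof}

\section{Rigidity and extinction of the critical solution}\label{s6}

We work on a long time interval $[0,T]$. Given $\Lambda\ge1$ and $0<\kappa\le1$, we set
\begin{equation}\label{par}
L=\Lambda T^{1/5},\qquad\eps\in2^{\mathbb Z},\quad\kappa T^{-2/5}\le\eps<2\kappa T^{-2/5}.
\end{equation}
All statements are for $T$ large, depending on $\Lambda$ and $\kappa$. The implicit constants do not depend on $T$, $\Lambda$ or $\kappa$.

\subsection{The low longitudinal frequencies}
We remove from $u$ a free wave which carries its small frequencies $\xi$ at time zero. Put
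$$h(t)=U(t)Q_{\le\eps}u(0),\qquad v=u-h,$$
so that
\begin{equation}\label{veq}
\partial_tv+\partial_x(\Delta v+f)=0.
\end{equation}
Note that $\sup_t\|h(t)\|_{H^1}\to0$ as $T\to\infty$. The virial functional will be bounded by
$$\|\phi\|_*^2=\int\frac{|\zeta|+L^{-1}}{|\xi|}\,|\widehat\phi(\zeta)|^2d\zeta .$$

\begin{lemma}\label{lowxi}
We have
\begin{gather}
\int_0^T\|h\|_6^6\,dt\lesssim1,\qquad\int_0^T\|\nabla h\|_\infty\,dt\lesssim(\eps T)^{2/3},\label{hb}\\
\|v(0)\|_*^2+\|v(T)\|_*^2\lesssim(\eps T)^{2/3}+\frac{\eps T}L+o(\eps^{-1})\qquad\text{as }T\to\infty.\label{vb}
\end{gather}
\end{lemma}

\begin{proof}
For $t>0$, the first formula in \eqref{nw}, together with \eqref{k2} and \eqref{f1}, gives
$$\|P_Nh(t)\|_\infty\lesssim\min(N,t^{-1/3})\langle N\rangle^{-1/2}.$$
Summing in $N$, we get $\|h(t)\|_\infty\lesssim t^{-3/10}$. So $\|h(t)\|_6^6\lesssim\min(1,t^{-6/5})$, which is the first bound.

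Next we use \eqref{k4} in \eqref{nw}, integrating over the past if $\tau>0$ and over the future if $\tau<0$. For all $t$ and all $\nu,N>0$, this gives
\begin{equation}\label{free}
\|U(\tau)P_NQ_\nu u(t)\|_\infty\lesssim(\nu/N)^{2/3}\langle N\rangle^{-1/2}|\tau|^{-1/3}.
\end{equation}
Multiplying by $N$ and summing over $N$ and $\nu\le\eps$, we obtain $\|\nabla h(t)\|_\infty\lesssim\eps^{2/3}t^{-1/3}$. This proves \eqref{hb}.

For \eqref{vb}, write $v(0)=Q_{>\eps}u(0)$ and $v(T)=Q_{>\eps}u(T)+Q_{\le\eps}D$, where
$$D=u(T)-U(T)u(0)=-\int_0^TU(T-s)\partial_xf(s)\,ds .$$
By Proposition \ref{h1}, uniformly in $t$,
$$\eps\|Q_{>\eps}u(t)\|_*^2\le\int_{|\xi|\ge\eps}\frac\eps{|\xi|}(1+|\zeta|)|\widehat u(t)|^2d\zeta\to0.$$

Let $D_{N,\nu}=P_NQ_\nu D$. In $(D_{N,\nu},D_{N,\nu})$ we use one expression for $D$ in each factor. Since $\|\partial_xP_NQ_\nu f\|_1\lesssim\nu$, \eqref{free} gives
\begin{equation}\label{d1}
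\nu^{-1}\|D_{N,\nu}\|_2^2\lesssim\Big(\frac\nu N\Big)^{2/3}\langle N\rangle^{-1/2}\int_0^T\big(s^{-1/3}+(T-s)^{-1/3}\big)ds\lesssim\Big(\frac{\nu T}N\Big)^{2/3}\langle N\rangle^{-1/2}.
\end{equation}
Bernstein's inequality also gives $\|D_{N,\nu}\|_2\lesssim T\nu(\nu N^2)^{1/2}$. Combining the two bounds,
\begin{equation}\label{d2}
\nu^{-1}\|D_{N,\nu}\|_2^2\lesssim\nu T\min\big((\nu N^2T)^{-1/3},\,\nu N^2T\big).
\end{equation}
We multiply \eqref{d1} by $N$ and \eqref{d2} by $L^{-1}$, and sum over $N$ and $\nu\le\eps$. The result is $\|Q_{\le\eps}D\|_*^2\lesssim(\eps T)^{2/3}+\eps T/L$.
\end{proof}

\subsection{A weight adapted to the trajectory}
We use the following case of the theorems of Brenier \cite{Br} and McCann \cite{Mc}. For a bounded open set $\Omega\subset\R^2$, there is a convex function $a_0$ whose gradient pushes the normalized Lebesgue measure of $\Omega$ to that of the unit disc, and whose Alexandrov Hessian satisfies
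$$\det D^2a_0=\pi/|\Omega|\qquad\text{a.e. in }\Omega.$$
Replacing $a_0$ by the supremum of its tangent planes at points of $\Omega$, we may assume that it is convex and $1$-Lipschitz on $\R^2$. The arithmetic-geometric mean inequality then gives, in the sense of measures,
\begin{equation}\label{ma}
\Delta a_0\ge2(\pi/|\Omega|)^{1/2}\,1_\Omega .
\end{equation}

\begin{lemma}\label{weight}
There are $\delta>0$, depending only on $E_C$, and a smooth convex function $a=a(y)$ such that, for $0\le t\le T$,
\begin{gather}
|D^ja|\lesssim L^{1-j}\qquad(1\le j\le4),\label{a1}\\
\Delta a(y)\gtrsim(TL)^{-1/2}\qquad\text{if }|y-y(t)|\le L,\label{a2}\\
\int D^2a(\nabla_yv,\nabla_yv)\,dz\ge\frac{1+\delta}3\int\Delta a\;v^6\,dz-CL^{-3}.\label{a3}
\end{gather}
\end{lemma}

\begin{proof}
Let $\Omega$ be the union of the discs $B(y(t),2L)$, $0\le t\le T$. By \eqref{lip} it is covered by $O(T/L)$ discs of radius $O(L)$, so $|\Omega|\lesssim TL$. Let $a_0$ be as above, and let $b$ be its convolution with $L^{-2}(1+|y/L|^2)^{-2}$. Then $b$ is convex and satisfies \eqref{a1}. By \eqref{ma}, $\Delta b\gtrsim(TL)^{-1/2}$ on $\Omega$. Since $\Delta a_0\ge0$, there is an absolute constant $C_*$ such that
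\begin{equation}\label{har}
\Delta b(y)\le C_*\Delta b(y')\qquad\text{if }|y-y'|\le2L.
\end{equation}

Fix $E'\in(E_C,E_W)$ and define $\delta$ by $1+2\delta=(E_W/E')^2$. Choose a smooth $0\le\chi\le1$, supported in the unit disc and so close to its indicator function that
\begin{equation}\label{chi}
(1+2\delta)\Big(1-C_*\frac{\int(\chi^2-\chi^6)}{\int\chi^2}\Big)\ge1+\delta .
\end{equation}
For $p\in\R^2$ put $\chi_p(y)=\chi((y-p)/L)$, and let $\gamma=L^2\int\chi^2$. We define
$$a(y)=\gamma^{-1}\int\chi_p(y)^2\,b(p)\,dp .$$
This is a convolution, so \eqref{a1} and \eqref{a2} hold.

Let $n,n^\perp$ be an orthonormal basis of $\R^2_y$. Since $\|h\|_{H^1}\to0$ and $\|v\nabla\chi_p\|_2\lesssim1/L$, Lemma \ref{two} gives
$$\|\partial_x(\chi_pv)\|_2\,\|\partial_{n^\perp}(\chi_pv)\|_2\le E_C+o(1)\le E',$$
uniformly in $t$, $p$ and $n$. Hence, by \eqref{asob},
\begin{align*}
\int\chi_p^2(\partial_nv)^2&=\|\partial_n(\chi_pv)\|_2^2+\int\chi_p(\partial_n^2\chi_p)v^2\\
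&\ge\frac{1+2\delta}3\int\chi_p^6v^6-CL^{-2}\int_{|y-p|\le L}v^2 .
\end{align*}
Apply this to the two eigenvectors of $D^2b(p)$, multiply by the nonnegative eigenvalues, add, and integrate against $\gamma^{-1}dp$. On the left we obtain the left side of \eqref{a3}. The error is $O(L^{-3})$, because $\Delta b\lesssim L^{-1}$ and $\|v\|_2\lesssim1$. Finally, \eqref{har} and \eqref{chi} give, for every $y$,
$$(1+2\delta)\,\gamma^{-1}\int\chi_p(y)^6\Delta b(p)\,dp\ge(1+\delta)\,\Delta a(y).$$
This proves \eqref{a3}.
\end{proof}

\subsection{The transverse Morawetz estimate}

\begin{proposition}[Rigidity]\label{rigid}
The solution described in Theorem \ref{crs} does not exist.
\end{proposition}

\begin{proof}
The operator $\cA=\nabla a\cdot\nabla_y+\frac12\Delta a$ is skew-symmetric and commutes with $\partial_x$. Let $B=|D_y|+L^{-1}$. By \eqref{a1}, $\cA B^{-1}$ is bounded on $L^2$, uniformly in $L$. By duality and interpolation, so is $B^{-1/2}\cA B^{-1/2}$. Thus the quadratic form
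$$V[\phi]=\tfrac12(\partial_x^{-1}\phi,\cA\phi)$$
satisfies $|V[\phi]|\lesssim\|\phi\|_*^2$.

Let $J_n$ be the Fourier projection onto $\{|\xi|\ge1/n,\ |\zeta|\le n\}$, and put $v_n=J_nv$. Since $\partial_x^{-1}\cA$ is symmetric, \eqref{veq} gives
\begin{align*}
\frac d{dt}V[v_n]&=-(\Delta v_n+J_nf,\cA v_n)\\
&=\int D^2a(\nabla_yv_n,\nabla_yv_n)-\frac14\int\Delta^2a\;v_n^2-(J_nf,\cA v_n).
\end{align*}
By \eqref{emb}, $u\in(L^6\cap L^{12})([0,T]\times\R^3)$, so $f\in L^2([0,T]\times\R^3)$. We may therefore integrate in time and let $n\to\infty$ on the right side. Note that
$$(f,\cA v)=\frac13\int\Delta a\;u^6-\frac12\int\Delta a\;u^5h-\int f\,\nabla a\cdot\nabla_yh .$$
Using \eqref{a1}, \eqref{a3} and \eqref{f1}, we arrive at
\begin{multline*}
\int_0^T\!\!\int\Delta a\Big(\frac{1+\delta}3(u-h)^6-\frac13u^6+\frac12u^5h\Big)dz\,dt\\
\le C\Big(\|v(0)\|_*^2+\|v(T)\|_*^2+\frac T{L^3}+\int_0^T\|\nabla h\|_\infty\,dt\Big).
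\end{multline*}

By Young's inequality, the expression in parentheses on the left is at least $\frac\delta6u^6-Ch^6$. By Proposition \ref{h1}, $\int_{|y-y(t)|\le L}u^6\,dz\gtrsim1$ for all $t$. Since $\Delta a\ge0$, we conclude from \eqref{a2} and Lemma \ref{lowxi} that
$$\Big(\frac TL\Big)^{1/2}\lesssim\frac T{L^3}+(\eps T)^{2/3}+\frac{\eps T}L+o(\eps^{-1})+1 .$$
Insert \eqref{par}, divide by $T^{2/5}$, and let $T\to\infty$. This gives
$$\Lambda^{-1/2}\lesssim\Lambda^{-3}+\kappa^{2/3}+\kappa\Lambda^{-1}.$$
Letting $\kappa\to0$ and then taking $\Lambda$ large, we reach a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{crs} and Proposition \ref{rigid} show that $E_C=E_W$. Thus $\mathcal L(E)<\infty$ for all $E<E_W$, and the first assertion follows from Proposition \ref{crit}.

Suppose now that $E[u_0]<E_W$ and $\|\nabla u_0\|_2^2\ge3E_W$. By \eqref{trap}, $u_0\notin\cW$, so $u(t)\notin\cW$ on the whole lifespan. Hence
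$$\|u(t)\|_6^6=3\|\nabla u(t)\|_2^2-6E[u_0]>3E_W.$$
A scattering solution tends to zero in $L^6$, so $u$ does not scatter.
\end{proof}

\end{document}
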